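# Simulatable Extraction from One-Way Functions and Round-Optimal Post-Quantum Multi-Party Computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A simulation-based proof must extract the adversary's input while leaving the adversary in the state it would have reached anyway. For classical protocols and quantum adversaries, extraction with negligible error in strict polynomial time has so far required oblivious transfer or other public-key assumptions. One-way functions were only known to give inverse-polynomial error.

We show that post-quantum one-way functions suffice, in any super-constant number of rounds and for polynomially many parallel sessions. Our extractor expresses the real execution, with the extracted value attached, as a short linear combination of rewinding experiments. It then implements this combination by amplitude amplification.

As a consequence, constant-round semi-honest oblivious transfer yields post-quantum $n$-party computation against $n-1$ malicious parties, with negligible simulation error, in any super-constant number of rounds. The previous bound from this assumption was polynomial. Ours is optimal for black-box simulation unless $\mathsf{NP}\subseteq\mathsf{BQP}$.

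## 1 Introduction

Multi-party computation (MPC) lets distrustful parties evaluate a function of their private inputs. A typical security proof builds a simulator that learns the corrupted inputs by rewinding the adversary, and then resumes the execution as though nothing had happened. Classically, resuming is easy because the simulator keeps a copy of the adversary's state. Extraction needs only one-way functions, and constant-round MPC needs only constant-round semi-honest oblivious transfer (OT) [Goy11, LP11].

A *post-quantum* protocol has classical honest parties and channels, but must withstand quantum adversaries. Their states cannot be copied, and rewinding may damage them. Extraction that avoids this damage is called *simulatable*.

Two gaps separate this setting from the classical one. First, simulatable extraction from one-way functions is known only with error $\varepsilon$ in time $\mathrm{poly}(1/\varepsilon)$ [CCLY22]. The construction with negligible error in [CLPY25] assumes OT, and its authors note that this may not be minimal. Second, MPC with negligible error from semi-honest OT is known in $\omega(1)$ rounds for two parties, but only in polynomially many rounds for $n$ parties [CLPY25].

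In this work we close both gaps. The main tool is a rewinding theorem under which sequential repetition reduces the *disturbance* caused by extraction exponentially, while the running time grows only polynomially.

### 1.1 Contributions

Let $\lambda$ be the security parameter. Let $k=k(\lambda)\le\lambda$ be any efficiently computable function that tends to infinity. We give:

- a general theorem that turns state-destroying extractors for a unique value into a simulatable extractor (Theorem 1);
- a public-coin, $O(k)$-round extractable commitment from black-box use of one-way functions, whose extractor has negligible statistical error and handles polynomially many parallel sessions (Theorem 2);
- a compiler, from one-way functions, that turns any $r$-round semi-honest $n$-party protocol into a maliciously secure one with $O(k+r)$ rounds (Theorem 3).

To our knowledge, no classical-message commitment with negligible-error, strict polynomial-time simulatable extraction was previously known from one-way functions, in any number of rounds.

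**Limitations of our results.** We prove stand-alone security with abort, for static corruptions and with a broadcast channel. Parallel extraction needs a polynomial bound on the number of sessions in advance, and returns the values only when all sessions accept. Our simulators use the adversary as a black box. However, unlike the polynomial-round protocol of [CLPY25], our compiler uses the code of the underlying primitives.

**Structure of paper.** Section 2 discusses earlier work. Section 3 fixes the model, states the results we import, and illustrates the method. Section 4 presents the rewinding theorem and Section 5 its applications. The appendices contain the deferred proofs.

## 2 Related Work

Watrous [Wat09] showed how to rewind a quantum adversary when the probability of success is nearly independent of its state. Unruh [Unr12] obtained quantum proofs of knowledge, with an extractor that may destroy the state. We use both arguments. Simulatable extraction with negligible error is known from public-key assumptions [HSS11, LN11, BS20, ACL21, CLPY25]. With quantum communication, it is known from one-way functions [BCKM21, GLSV21].

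Chia, Chung, Liang and Yamakawa [CCLY22] obtain constant-round extraction from one-way functions with inverse-polynomial error. Lombardi, Ma and Spooner [LMS22] reach negligible error in a model of coherent expected running time, which gives inverse-polynomial error in strict polynomial time. Like these works, we rely on the uniqueness of the extracted value.

The closest work is by Chatterjee, Liang, Pandey and Yamakawa [CLPY25]. From semi-honest OT they build $\omega(1)$-round extractable commitments, $\omega(1)$-round two-party computation, and polynomial-round MPC. They also treat parallel extraction and constant-round MPC with inverse-polynomial error. Constant-round MPC with negligible error is known from learning with errors and a circular-security assumption, using non-black-box simulation [ABG+21, LPY23].

Linear combinations of unitaries and oblivious amplitude amplification come from Hamiltonian simulation [CW12, BCC+15]; see also [GSLW19]. Our new ingredient is the decomposition to which we apply them (Lemma 2). Our commitment combines the share-and-open method of [PRS02] with a linear consistency check, as used for homomorphic commitments [FJNT16]. Our compiler follows [GMW87]. It simulates proofs using a trapdoor protected by a non-malleable commitment, as in [BPS06, LPV09].

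## 3 Overview: Simulation-Based Security and Quantum Rewinding

### 3.1 Simulation-Based Security

Efficient adversaries and distinguishers are polynomial-size quantum circuits with quantum advice, and all assumptions are made against this class. A reduction may therefore fix a prefix of an experiment and take as advice both the remaining quantum state and any short function of that prefix.

An adversary is a sequence of unitaries on a private register and a message register. A *black-box* simulator may apply these unitaries and their inverses, and may act on the message register. We allow efficiently computable one-qubit gates. Passing to a finite gate set adds exponentially small error.

There are $n=\mathrm{poly}(\lambda)$ parties, who communicate in synchronous rounds over a broadcast channel. A rushing adversary controls a fixed nonempty set $I\subsetneq[n]$. Let $f$ be an efficient, possibly randomized, classical functionality. In the ideal execution the simulator submits inputs $x_I$ and receives their outputs $y_I$, where $y\leftarrow f(x)$. It then decides whether the honest parties all receive their outputs or all abort.

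A protocol *securely computes* $f$ if it is correct and has a strict polynomial-time quantum simulator with the following property. For every efficient adversary and all inputs, the adversary's final state together with the honest outputs is computationally indistinguishable in the real and ideal executions.

A protocol $\pi$ is *semi-honestly secure* for $f$ if it is correct and there is an efficient $\mathsf{Sim}_\pi$ such that, for all $I$ and $x$,
$$(\rho_I,\ \tau,\ \text{honest outputs})\ \approx_c\ (\mathsf{Sim}_\pi(I,x_I,y_I),\ y_{[n]\setminus I}).$$
Here $\rho_i$ is the random tape of party $i$, and $\tau$ is the transcript of an honest execution.

### 3.2 Background

We import the following results. The first three assume post-quantum one-way functions.

**B1. Commitments [Nao91, HILL99].** There is a two-message commitment $\mathsf{Com}$ that uses the one-way function as a black box. The receiver sends a reusable random string $\sigma$. The scheme is computationally hiding for every $\sigma$. Except with probability $2^{-\lambda}$, the string $\sigma$ is *binding*: no commitment under $\sigma$ can be opened to two values.

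**B2. Proofs [Blu86, FS90, Wat09].** $\mathsf{NP}$ has constant-round public-coin proofs with perfect completeness and negligible statistical soundness error that are witness indistinguishable against quantum verifiers.

**B3. Non-malleable commitments [LPY23].** There is a constant-round, perfectly correct, statistically binding commitment $\mathsf{NM}$ for $\lambda$-bit strings with tags in $[n]$, with the following property. Let $\mathsf{val}(\tau)$ be the unique value to which an accepted transcript $\tau$ can be opened, and $\bot$ in all other cases. Suppose an efficient adversary receives a commitment to $v$ under one tag, and concurrently commits to an honest receiver under a different tag, with transcript $\tau$. Then the pair consisting of its output state and $\mathsf{val}(\tau)$ is computationally indistinguishable for any two choices of $v$.

**B4. Semi-honest MPC [GMW87, BMR90].** An $r$-round semi-honest OT protocol implies one-way functions and an $O(r)$-round semi-honestly secure protocol for every $f$. Private channels are emulated by key agreement, which follows from OT [GKM+00]. These reductions never rewind the distinguisher, and apply to quantum distinguishers.

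**B5. Lower bound [CCLY21].** Unless $\mathsf{NP}\subseteq\mathsf{BQP}$, there is no constant-round post-quantum zero-knowledge argument for $\mathsf{NP}$ with black-box simulation.

### 3.3 Example: Two Slots

Suppose a committer is bound to a value $w$ and answers two challenges in sequence. Let $M_j$ describe an accepting run of the $j$-th exchange, which we call a *slot*. Before slot $j$ we could run a crude extractor. On a state $\varphi$, it succeeds with probability $\langle\varphi|B_j|\varphi\rangle$ for some operator $0\preceq B_j\preceq1$.

Put $F_j=(1-B_j)^T$. This operator suppresses the states on which extraction is likely. The remaining states rarely pass the slot, so $\|M_jF_j\|\le\varepsilon$ for an inverse polynomial $\varepsilon$. Now
$$M_2M_1=M_2M_1(1-F_1)+M_2(1-F_2)M_1F_1+M_2F_2M_1F_1 .$$
The last term has norm at most $\varepsilon^2$. Each of the other terms contains a factor $B_j$, that is, a successful extraction, so it can be made to output $w$.

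An extractor that measured its attempts would record which one succeeded, and the terms would no longer add up to $M_2M_1$. We instead run them in superposition and postselect on erasing that record. Once rejecting runs are included, the sum is nearly an isometry. The postselection therefore succeeds with nearly the same probability on every state, and this allows it to be amplified.

### 3.4 The Main Theorem

**Theorem (informal).** *Suppose that each of $k$ sequential slots has an extractor for the same value $w$, which may destroy the adversary's state. Then one can produce the real transcript and final state, together with $w$ whenever all slots accept. The error is $O(\varepsilon^k)$ and the running time is $\mathrm{poly}(k,1/\varepsilon)$.*

Taking $\varepsilon=\lambda^{-\Omega(1)}$ makes the error negligible as soon as $k\to\infty$.

## 4 Extraction by Linear Combination

### 4.1 Slots and Probes

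Let $\mathcal H$ be the adversary's finite-dimensional state space. Operators act as the identity on registers that are not mentioned.

**Definition 1 (Slot).** A *slot* is an isometry $R:\mathcal H\to\mathcal H\otimes\mathsf{Rec}$, given by a circuit in which the record register $\mathsf{Rec}$ starts at zero. It comes with an efficiently testable acceptance projector $\Pi$ on $\mathsf{Rec}$. Its *accepting part* is $M=\Pi R$.

**Definition 2 (Probe).** A *probe for $w$* is a unitary circuit $Y$ on $\mathcal H$ and ancillas. The ancillas include a success qubit and an output register. For every $\varphi$, the successful component of $Y|\varphi\rangle|0\rangle$ must have output $w$. Writing $S$ for the success projector, we put
$$B=\langle0|Y^\dagger SY|0\rangle .$$
The probe has *quality* $(T,\gamma)$ for a slot if, whenever $\|\varphi\|\le1$,
$$\langle\varphi|B|\varphi\rangle\le\frac1{2T}\quad\Longrightarrow\quad\|M\varphi\|^2\le\gamma .$$

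**Definition 3 (Block encoding).** A unitary circuit *block-encodes* $K$ if $K$ is the operator obtained by starting all non-input registers at zero, running the circuit, and projecting designated *work* registers onto zero. The other registers form the output.

### 4.2 Simulatable Extraction

We encode $\bot$ as the zero string and $w$ as a nonzero string.

**Theorem 1 (Simulatable extraction).** *Let $R_1,\dots,R_k$ be slots with separate records. Suppose each has a probe $Y_j$ of quality $(T,\gamma)$ for the same value $w$. Put $R=R_k\cdots R_1$, $M=M_k\cdots M_1$, and*
$$W=(R-M)\otimes|\bot\rangle+M\otimes|w\rangle .$$
*There is a circuit $E$, efficiently constructible without knowing $w$, such that*
$$\big\|E\,|\psi\rangle|0\rangle-(W|\psi\rangle)|0\rangle\big\|\le6\gamma^{k/2}$$
*for every unit vector $\psi$, possibly entangled with a reference system. It makes $O(k^2T^2)$ uncontrolled calls to the slots, the probes and their inverses.*

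The isometry $W$ is the real execution with $w$ attached exactly when all slots accept. The proof relies on two lemmas. The first is a robust form of oblivious amplitude amplification [BCC+15, GSLW19], which we prove in Appendix A for completeness.

**Lemma 1 (Amplification).** *Suppose $G$ block-encodes $K$, and $\|\alpha K-W\|\le\delta$ for an isometry $W$ and a known $\alpha\ge1$. Then a circuit with $2\lceil\alpha\rceil+1$ calls to $G$ and $G^\dagger$ implements $W\otimes|0\rangle$ to within $6\delta$ in operator norm.*

The second is proved in Appendix B.

**Lemma 2 (Decomposition).** *Under the hypotheses of Theorem 1, a circuit with $O(kT)$ uncontrolled calls, efficiently constructible without knowing $w$, block-encodes an operator $K$ with $\|(kT+1)K-W\|\le\gamma^{k/2}$.*

*Proof of Theorem 1.* Apply Lemma 1 to the circuit of Lemma 2, with $\alpha=kT+1$. Tensoring with the identity on a reference system does not change the operator norm. ∎

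The theorem applies to every proof of knowledge with unique witnesses in the sense of [Unr12]. There, acceptance probability $p\ge\kappa$ implies extraction probability at least $(p-\kappa)^D/q$, for a constant $D\ge1$ and a polynomial $q$. Take a purified execution as the slot and the purified extractor as the probe. Normalizing $\varphi$ shows that the quality is $(T,\ \kappa+(q/2T)^{1/D})$. For $\kappa\le1/2$, any $\omega(\log\lambda)$ sequential repetitions are thus simulatable with negligible error.

## 5 Applications

### 5.1 Extractable Commitments

Let $N$ be a polynomial bound on the number of parallel sessions, and put $d=\lceil\log_2(2N\lambda)\rceil$. The scheme $\mathsf{EC}$ commits to $m\in\{0,1\}^\ell$ as follows. Malformed messages are replaced by default strings of the correct length.

**Preamble.**

1. The receiver sends $\sigma$, which is used for all instances of $\mathsf{Com}$ below.
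2. The committer picks a random $p\in\{0,1\}^\lambda$ and sets $\mu=(m,p)$. For each $(j,a)\in[k]\times[d]$ it picks a random *pair* of shares with $s_{j,a,0}\oplus s_{j,a,1}=\mu$. It commits to every share.
3. The receiver sends a random matrix $Z\in\mathbb F_2^{\lambda\times\ell}$. This defines the linear map $h(m',p')=Zm'\oplus p'$.
4. The committer sends $\eta=h(\mu)$.

**Slot $j$, for $j=1,\dots,k$.**

1. The committer commits to $e_a=h(s_{j,a,0})$ for each $a\in[d]$.
2. The receiver sends a random $c\in\{0,1\}^d$.
3. The committer opens $e_a$ and $s_{j,a,c_a}$ for each $a$.

After the last slot, the receiver accepts if all openings are valid and $h(s_{j,a,c_a})=e_a\oplus c_a\eta$ holds throughout.

**Decommitment.** A decommitment to $m$ consists of openings of both shares of any one pair. Their XOR must have the form $(m,p)$ with $h(m,p)=\eta$.

Call a preamble *good* if $\sigma$ is binding and $h$ is injective on the set of XORs of those pairs whose two commitments can both be opened. Every decommitment has an XOR that hashes to $\eta$. A good preamble can therefore be decommitted to at most one string. We call this string its *value*, and take the value to be $\bot$ if there is none.

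**Theorem 2 (Extractable commitments).** *Assume post-quantum one-way functions. The scheme $\mathsf{EC}$ is public-coin, has $3k+4$ messages, and has the following properties.*

1. *Binding. Against any committer, the preamble is good except with probability $(kd)^22^{-\lambda}$.*
2. *Hiding. Commitments to any two strings are computationally indistinguishable.*
3. *Extraction. Let any quantum committer run at most $N$ sessions in parallel with honest receivers, and fix good preambles. Consider the transcript of the slots, the committer's final state, and the list of values, with the list replaced by $\bot$ unless all sessions accept. A strict polynomial-time black-box extractor produces this triple to within trace distance $6\lambda^{-k/6}$, using $O(k^2\lambda^2)$ calls. If some value is $\bot$, all sessions accept with probability at most $\lambda^{-k/3}$.*

The proof is in Appendix C.

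### 5.2 The Multi-Party GMW Compiler

Let $\pi$ be a protocol with $r\ge1$ rounds. We use $\mathsf{EC}$ with $N=n^2$. Each step below runs in parallel for all ordered pairs $(i,j)$ of distinct parties.

1. Party $i$ commits to a random $v_{ij}\in\{0,1\}^\lambda$ toward $j$, using $\mathsf{NM}$ with tag $i$. Call the transcript $\mathsf{nm}_{ij}$. An instance that halts early is padded with empty messages, and the protocol continues.
2. Party $j$ commits to a random $t_{ij}\in\{0,1\}^\lambda$ toward $i$, using $\mathsf{EC}$.
3. Party $i$ broadcasts a random $b_{ij}\in\{0,1\}^\lambda$. In the next round, $j$ decommits to $t_{ij}$.
4. Party $i$ picks random strings $q_{i1},\dots,q_{in}$, each as long as a random tape of $\pi$. It commits to $X_i=(x_i,q_{i1},\dots,q_{in})$ toward $j$, using $\mathsf{EC}$. Call the preamble $\mathsf{com}_{ij}$.
5. Party $i$ broadcasts $q_{il}$ for all $l\ne i$. Its random tape is $\rho_i=\bigoplus_lq_{li}$.
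6. The parties run $\pi$ and take its outputs. After every round of $\pi$, party $i$ proves $\mathsf{Correct}_{ij}\vee\mathsf{Trap}_{ij}$ to $j$ using B2, with a witness for $\mathsf{Correct}_{ij}$.

The two $\mathsf{NP}$ statements are as follows.

- $\mathsf{Correct}_{ij}$: the preamble $\mathsf{com}_{ij}$ has a decommitment to some $X_i$ that agrees with the broadcasts of $i$ in Step 5. Moreover, all messages of $i$ in $\pi$ so far are correct for the input $x_i$ and the tape determined by $q_{ii}$ and Step 5.
- $\mathsf{Trap}_{ij}$: for some coins, the honest $\mathsf{NM}$ committer with tag $i$ and input $b_{ij}\oplus t_{ij}$ produces the committer's messages in $\mathsf{nm}_{ij}$.

All checks in Steps 2–6 are public. Every party performs all of them at the end of each batch of commitments, decommitments or proofs, and aborts if any fails.

**Theorem 3 (Compiler).** *Assume post-quantum one-way functions. If $\pi$ is semi-honestly secure for $f$, the compiled protocol securely computes $f$ in $O(k+r)$ rounds. Its simulator is black-box and calls the adversary $O(k^2\lambda^2+r)$ times.*

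The proof is in Appendix D. The simulator extracts only twice, each time from a whole batch of sessions. The two extractions are consecutive, so their costs add.

**Corollary 1.**

1. *Post-quantum one-way functions give $O(k)$-round secure protocols for $n$-party flipping of polynomially many coins, and for zero-knowledge arguments of knowledge for $\mathsf{NP}$.*
2. *An $r$-round post-quantum semi-honest OT protocol gives $O(k+r)$-round secure computation of every $f$.*
3. *For constant $r$, the resulting $\omega(1)$ round complexity is optimal for black-box simulation unless $\mathsf{NP}\subseteq\mathsf{BQP}$.*

*Proof.* Both tasks in the first part have one-round semi-honest protocols. For coin flipping, party 1 broadcasts its random tape. For the functionality that takes a statement and witness from the prover and reveals the statement and the verdict, the prover announces these two items. Now apply Theorem 3. The second part follows from B4 and Theorem 3. For the third, a constant-round protocol for the zero-knowledge functionality would contradict B5. ∎

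## 6 Future Work

Our commitment uses its one-way function as a black box, whereas our compiler proves statements about cryptographic computations. A fully black-box $n$-party construction with $\omega(1)$ rounds remains open. We have also not optimized the extractor, and do not know the best trade-off between its running time and its error for a given number of slots.

## A Amplification: Proof of Lemma 1

Two isometries differ by at most $2$ in norm, so we may assume $\delta\le1/2$. Put
$$L=\lceil\alpha\rceil,\qquad\theta=\frac{\pi}{4L+2},\qquad s=\sin\theta\le\min(1/2,\,1/\alpha).$$
Add to $G$ a work qubit that is rotated to have amplitude $\alpha s$ on $|0\rangle$. Let $P$ project onto states whose non-input registers are zero, and let $Q$ project onto states whose work registers are zero. Regard $W$ as a map from $\operatorname{im}P$ to $\operatorname{im}Q$. Then $K'=QGP$ satisfies $\|K'-sW\|\le s\delta$.

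Take a singular value decomposition $K'v_a=\sin\theta_a\,u_a$ with $\theta_a\in[0,\pi/2]$. The $v_a$ form an orthonormal basis of $\operatorname{im}P$, and the $u_a\in\operatorname{im}Q$ are orthonormal. Since $W$ is an isometry, $|\sin\theta_a-s|\le s\delta$, and so $0<\sin\theta_a\le3/4$. The derivative of $\arcsin$ is below $2$ on $[0,3/4]$. Hence $|\theta_a-\theta|\le2\theta\delta$.

Write $Gv_a=\sin\theta_a\,u_a+\cos\theta_a\,u'_a$ with $u'_a\in\ker Q$. Because $G$ is unitary, the $u'_a$ are orthonormal. The planes $\operatorname{span}(u_a,u'_a)$ are therefore mutually orthogonal.

On the $a$-th plane, $1-2Q$ reflects about $u'_a$ and $G(2P-1)G^\dagger$ reflects about $Gv_a$. Their product rotates the plane by $2\theta_a$. Thus the circuit
$$G'=\big(G(2P-1)G^\dagger(1-2Q)\big)^LG$$
satisfies
$$G'v_a=\sin\big((2L+1)\theta_a\big)u_a+\cos\big((2L+1)\theta_a\big)u'_a .$$
The angle $(2L+1)\theta_a$ is within $\pi\delta$ of $\pi/2$, so $\|G'v_a-u_a\|\le\pi\delta$.

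Let $U=\sum_a|u_a\rangle\langle v_a|$. The error vectors lie in orthogonal planes, so $\|G'P-U\|\le\pi\delta$. We also have $\|U-K'/s\|\le\delta$ and $\|K'/s-W\|\le\delta$. The total error is at most $(\pi+2)\delta\le6\delta$. ∎

## B Decomposition: Proof of Lemma 2

**The identity.** Put $F_j=(1-B_j)^T$. Every $b\in[0,1]$ satisfies $b(1-b)^{2T}\le1/(2T)$. For a unit vector $\psi$, the vector $\varphi=F_j\psi$ therefore has $\|\varphi\|\le1$ and $\langle\varphi|B_j|\varphi\rangle\le1/(2T)$. The quality of the probe gives $\|M_jF_j\|\le\sqrt\gamma$.

For $0\le j\le k$ define
$$D_j=M_k\cdots M_{j+1}\,(M_jF_j)\cdots(M_1F_1).$$
Then $D_0=M$ and $\|D_k\|\le\gamma^{k/2}$. For $(j,t)\in[k]\times[T]$ define
$$K_{j,t}=M_k\cdots M_j\;B_j(1-B_j)^{t-1}\,(M_{j-1}F_{j-1})\cdots(M_1F_1).$$
Since $\sum_{t=1}^TB_j(1-B_j)^{t-1}=1-F_j$, we have $\sum_tK_{j,t}=D_{j-1}-D_j$. Summing over $j$ gives
$$(R-M)\otimes|\bot\rangle+\sum_{j,t}K_{j,t}\otimes|w\rangle=W-D_k\otimes|w\rangle.\tag{1}$$

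**The gadgets.** Let $\mathsf{Out}$ be an output register, initially zero. A *gadget* for slot $j$ has fresh probe ancillas and a fresh flag qubit, all of which are work registers. It applies $Y_j$, then one of the operations below, and then $Y_j^\dagger$.

| Mode | Middle operation | Operator block-encoded |
|---|---|---|
| idle | none | $1$ |
| fail | flip the flag if the probe succeeded | $1-B_j$ |
| emit | if the probe succeeded, XOR its output into $\mathsf{Out}$; otherwise flip the flag | $B_j\otimes\mathsf X^w$ |

Here $\mathsf X^w$ denotes XOR with $w$ on $\mathsf{Out}$. The last entry is correct because every successful component of $Y_j|\varphi\rangle|0\rangle$ has output $w$. The mode affects only the middle operation, so the calls to $Y_j$ and $Y_j^\dagger$ are uncontrolled.

**The circuit.** We use one more work register, which holds an index $\iota\in\{0\}\cup([k]\times[T])$, and one more work flag.

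1. Prepare the uniform superposition over the $kT+1$ indices.
2. For $j=1,\dots,k$, run $T$ gadgets for slot $j$, labeled $(j,1),\dots,(j,T)$, and then run $R_j$. If $\iota=0$, all gadgets are idle. Otherwise gadget $\iota$ is in emit mode, all earlier gadgets are in fail mode, and all later ones are idle.
3. Flip the last flag if $\iota=0$ and all records accept, or if $\iota\ne0$ and some record rejects.
4. Apply the inverse of the preparation in Step 1.

Different gadgets have disjoint work registers, so their blocks multiply. The record of a slot is untouched by later gadgets and slots, so its acceptance projector commutes with them. Steps 2 and 3 therefore block-encode $(R-M)\otimes|\bot\rangle$ when $\iota=0$, and $K_{j,t}\otimes|w\rangle$ when $\iota=(j,t)$.

The whole circuit block-encodes the average $K$ of these $kT+1$ operators. By (1),
$$\|(kT+1)K-W\|=\|D_k\|\le\gamma^{k/2}.\qquad∎$$

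## C Extractable Commitments: Proof of Theorem 2

### C.1 Binding

If $\sigma$ is binding, the second message fixes at most $kd$ XORs before $Z$ is chosen. Consider distinct strings $(m,p)$ and $(m',p')$. They never collide under $h$ if $m=m'$, and otherwise collide with probability $2^{-\lambda}$. The failure probability is thus at most $\big(1+\binom{kd}2\big)2^{-\lambda}\le(kd)^22^{-\lambda}$.

### C.2 Hiding

Fix an efficient receiver and a distinguisher. Note that $2^d$ is polynomial in $\lambda$.

**Simulating a slot.** We follow Watrous's method. Fix $\sigma$, $Z$, $\eta$ and the shares with their openings. The shares need not be consistent with $\eta$. The *guessing procedure* for slot $j$ picks a random $g\in\{0,1\}^d$ and commits to
$$e_a=h(s_{j,a,g_a})\oplus g_a\eta\qquad(a\in[d]).$$
It succeeds if the receiver's challenge equals $g$, in which case it sends the requested openings.

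If these fresh commitments contained zeros, the challenge would be independent of $g$. By B1, the success probability is therefore within a negligible $\nu$ of $2^{-d}$. The bound is uniform over $j$, the fixed values and all receiver states, since the worst choice can be supplied as advice.

Purify the procedure, with a failure flag as its only work register. It block-encodes an operator $K$ with $\|2^dK^\dagger K-1\|\le2^d\nu$. By polar decomposition, $2^{d/2}K$ is within $2^d\nu$ of an isometry. Lemma 1 now gives a polynomial-size circuit that implements $2^{d/2}K$ up to negligible error. We call this circuit the *simulated slot*.

**The hybrids.** In game $\mathsf G_j$, all shares for slots $1,\dots,j$ are independent and uniform, and these slots are simulated. Everything else is honest. Game $\mathsf G_0$ is the real commitment. In $\mathsf G_k$, the strings $m$ and $p$ occur only in $\eta=Zm\oplus p$, which is uniform. Hence $\mathsf G_k$ is independent of $m$.

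To compare $\mathsf G_{j-1}$ with $\mathsf G_j$, replace slot $j$ in each by one run of the guessing procedure, and output $0$ if it fails. Call the resulting games $\mathsf G'$ and $\mathsf G''$.

In $\mathsf G'$ the shares of slot $j$ are consistent, so $e_a=h(s_{j,a,0})$ regardless of $g$. Hence
$$\Pr[\mathsf G'=1]=2^{-d}\Pr[\mathsf G_{j-1}=1].$$
The simulated slot implements $2^{d/2}K$, so
$$\Pr[\mathsf G''=1]=2^{-d}\Pr[\mathsf G_j=1]\pm\mathrm{negl}(\lambda).$$

Now sample $g$ at the very start. Games $\mathsf G'$ and $\mathsf G''$ differ only in the values committed at positions $(j,a,1-g_a)$. These are $s_{j,a,g_a}\oplus\mu$ in one game and uniform in the other. They are never opened or otherwise used. Both games are efficient, so by B1 their acceptance probabilities differ negligibly. Multiplying by $2^d$ and summing over $j$ proves hiding.

### C.3 Extraction

Fix good preambles, and let $w$ be the list of their values. We apply Theorem 1, treating the $j$-th slots of all sessions as one slot.

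**The slots.** Let $J$ be the isometry that runs the committer's first step in slot $j$ and copies its messages into a register $\mathsf{First}$. Let $U_c$ be its response unitary on the vector $c$ of challenges. Let $\Pi_c$ project onto the contents of $\mathsf{First}$ and of the response register that pass the checks for $c$ in every session. Put
$$P_c=U_c^\dagger\Pi_cU_c,\qquad A=\mathbb E_cP_c .$$
The slot $R_j$ applies $J$, prepares a uniform superposition over $c$, applies $U_c$, and copies the response. Its record consists of $\mathsf{First}$, $c$ and this copy. Measuring the records gives exactly the real execution, and $M_j^\dagger M_j=J^\dagger AJ$.

**The probes.** The probe applies $J$ and prepares uniform superpositions over $c$ and $c'$. It applies $U_c$ and writes the acceptance bit into an ancilla. On acceptance it also copies the opened shares, but not the randomness of the openings. It then applies $U_c^\dagger$ and repeats these operations with $c'$. It succeeds if both runs accept and $c,c'$ differ in every session. For each session it outputs the first $\ell$ bits of the XOR of the first pair on which the challenges differ.

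Both runs are checked against the same contents of $\mathsf{First}$, and $\sigma$ is binding. They therefore open each $e_a$ to the same string. If $c_a\ne c'_a$ in some session, the XOR of the two opened shares hashes to $\eta$, so the two openings form a decommitment. Hence this is a probe for $w$.

**The quality.** Since $\sigma$ is binding, the shares copied in an accepting run are determined by its challenge. The accepting branch of that run thus acts exactly as $P_c$. Moreover, $c$ and $c'$ agree in some session with probability at most $N2^{-d}\le1/(2\lambda)$.

Let $\|\varphi\|\le1$ and $\chi=J\varphi$. The following is Unruh's rewinding inequality [Unr12]:
$$\begin{aligned}
\langle\varphi|B_j|\varphi\rangle+\frac1{2\lambda}
&\ge\mathbb E_{c,c'}\|P_{c'}P_c\chi\|^2
=\mathbb E_c\|A^{1/2}P_c\chi\|^2\\
&\ge\|A^{3/2}\chi\|^2
\ge\langle\chi|A|\chi\rangle^3=\|M_j\varphi\|^6 .
\end{aligned}$$
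The second inequality is convexity of the squared norm. The third is Jensen's inequality for the spectral measure of $A$ in $\chi$, with any missing mass placed at zero.

The probe therefore has quality $(\lambda,\lambda^{-1/3})$. The extractor runs the circuit of Theorem 1 and measures the records and $\mathsf{Out}$. The trace distance between pure states is at most their Euclidean distance, so the error is at most $6\lambda^{-k/6}$.

Finally, if some value is $\bot$, no probe can succeed. Then $B_j=0$ and $\|M_j\|^2\le\lambda^{-1/3}$ for every $j$. It follows that $\|M\|^2\le\lambda^{-k/3}$. ∎

## D Compiler: Proof of Theorem 3

Correctness and the round count follow from the construction. Fix an efficient adversary, the corrupted set $I$, the inputs, and one honest party $j^\star$.

**Absorbing the context.** To *extract from* a set of parallel $\mathsf{EC}$ sessions with honest receivers, we run their preambles normally and then apply Theorem 2 to a single combined committer. This committer consists of the adversary and everything the honest parties do during the slots, except for choosing the challenges of those sessions. The other honest coins are sampled in advance, and honest computations are run reversibly. Messages are copied into fresh registers, which are measured after extraction. One call to the combined committer costs $O(1)$ calls to the adversary and polynomially many other gates.

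**The bad event.** For $i\in I$, let $\mathsf{Bad}_i$ be the event that the execution reaches Step 3 and
$$\mathsf{val}(\mathsf{nm}_{ij^\star})=b_{ij^\star}\oplus t_{ij^\star}.$$
If $\mathsf{Trap}_{ij^\star}$ is true, then $\mathsf{nm}_{ij^\star}$ is a possible transcript of two honest parties on input $b_{ij^\star}\oplus t_{ij^\star}$. By perfect correctness it is accepted and can be opened to that string. By statistical binding, $\mathsf{Trap}_{ij^\star}$ therefore implies $\mathsf{Bad}_i$ except with negligible probability. This holds in every hybrid below.

**Hybrid $\mathsf H_0$.** This is the real execution.

We claim that each $\mathsf{Bad}_i$ has negligible probability. Otherwise, fix the execution through Step 1 so as to preserve this probability. Take the remaining state and $\mathsf{val}(\mathsf{nm}_{ij^\star})$ as advice. Receive the commitment to $t_{ij^\star}$ externally, and emulate everything else until $b_{ij^\star}$ is broadcast. Then $b_{ij^\star}\oplus\mathsf{val}(\mathsf{nm}_{ij^\star})$ predicts a random committed $\lambda$-bit string before it is opened. This contradicts the hiding of $\mathsf{EC}$.

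**Hybrid $\mathsf H_1$.** In Step 2, extract from all sessions with a corrupted committer and an honest receiver. For honest $i$, let $\hat t_{ij}$ be the extracted value if $j\in I$, and let $\hat t_{ij}=t_{ij}$ otherwise. Throughout, a missing extracted value is replaced by zeros. In Step 3, honest $i$ broadcasts $b_{ij}=u_{ij}\oplus\hat t_{ij}$, where $u_{ij}$ is uniform and independent of everything else.

The strings $b_{ij}$ remain uniform. By Theorem 2, the joint state of the whole experiment is statistically close to that of $\mathsf H_0$. In particular, each $\mathsf{Bad}_i$ remains negligible.

**Hybrid $\mathsf H_2$.** In Step 1, honest $i$ commits to $u_{ij}$ instead of $v_{ij}$.

We change one session $(i,j)$ at a time. Fix $u_{ij}$ and $v_{ij}$ by averaging, and fix $i'\in I$. Build an adversary for B3 that receives session $(i,j)$ from an external committer and runs session $(i',j^\star)$ with an external receiver. It emulates the rest of Step 1 and outputs its entire state, including the transcript. The tags $i$ and $i'$ differ.

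The remainder of the experiment is efficient, including the extraction. It uses the private coins of neither external party, since honest proofs still use witnesses for $\mathsf{Correct}$. A distinguisher for B3 can therefore complete the experiment. Given $\mathsf{val}(\mathsf{nm}_{i'j^\star})$, it can also decide $\mathsf{Bad}_{i'}$. Hence $\mathsf H_2\approx_c\mathsf H_1$, and each $\mathsf{Bad}_{i'}$ remains negligible.

All later hybrids agree with $\mathsf H_2$ through Step 3. A union bound thus gives the following statement in each of them:

$(\star)$ *Except with negligible probability, $\mathsf{Trap}_{ij^\star}$ holds for no $i\in I$.*

**Hybrid $\mathsf H_3$.** Honest parties give all proofs using their $\mathsf{NM}$ coins as witnesses for $\mathsf{Trap}_{ij}$. The experiment aborts after Step 3 if, for some honest $i$, the decommitted $t_{ij}$ differs from $\hat t_{ij}$.

By Theorem 2, this new abort has negligible probability. Otherwise $b_{ij}\oplus t_{ij}=u_{ij}$, so both witnesses are valid. We switch one proof at a time and emulate all the others. No proof is ever rewound, so witness indistinguishability gives $\mathsf H_3\approx_c\mathsf H_2$.

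**Hybrid $\mathsf H_4$.** In Step 4, honest parties commit to zeros. They still use $x_i$ and $q_{il}$ in Steps 5 and 6.

The decommitments are no longer used, and Step 4 is not yet rewound. Switching one session at a time, the hiding of $\mathsf{EC}$ gives $\mathsf H_4\approx_c\mathsf H_3$.

**Hybrid $\mathsf H_5$.** In Step 4, extract from the sessions $(i,j^\star)$ with $i\in I$, obtaining
$$\hat X_i=(\hat x_i,\hat q_{i1},\dots,\hat q_{in}).$$
By Theorem 2, this hybrid is statistically close to $\mathsf H_4$. Moreover, the following holds except with negligible probability: if Step 4 is accepted, each $\mathsf{com}_{ij^\star}$ with $i\in I$ is good and has value $\hat X_i$.

We now change the order of sampling without changing the distribution. The honest strings $q_{li}$ are not used before Step 5. For $i\in I$, put
$$\rho_i=\bigoplus_{l\in I}\hat q_{li}\ \oplus\ \bigoplus_{l\notin I}q_{li}.$$
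We may sample this $\rho_i$ uniformly and then solve for $q_{j^\star i}$. For honest $i$, the string $q_{ii}$ is used only to form $\rho_i$, so this tape is uniform and independent whatever the adversary broadcasts. Thus all $n$ tapes can be sampled uniformly and independently right after Step 4, and the honest broadcasts in Step 5 use only the tapes $\rho_I$ among them.

**Hybrid $\mathsf H_6$.** After Step 4, compute an honest execution of $\pi$ on these tapes, with inputs $\hat x_I$ and the real honest inputs. Let $\tau$ be its transcript. In Step 6, honest parties send their messages from $\tau$, and give and check proofs as before. If there is no abort, they return their precomputed outputs.

Consider the proofs addressed to $j^\star$ in $\mathsf H_5$. By $(\star)$ and statistical soundness, except with negligible probability every accepted proof from $i\in I$ establishes $\mathsf{Correct}_{ij^\star}$. Its decommitment must be to $\hat X_i$.

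Once the first batch of proofs is accepted, all corrupted broadcasts in Step 5 therefore agree with the extracted strings. The input and tape in $\mathsf{Correct}_{ij^\star}$ are then $\hat x_i$ and $\rho_i$. By induction on the rounds of $\pi$, the transcript agrees with $\tau$ through every round whose proofs are accepted. Honest messages depend only on earlier rounds, so they agree with $\tau$ up to the moment of any abort. Hence $\mathsf H_6$ is statistically close to $\mathsf H_5$.

**Hybrid $\mathsf H_7$.** Sample $y\leftarrow f(\hat x_I,x_{[n]\setminus I})$ and $(\rho_I,\tau)\leftarrow\mathsf{Sim}_\pi(I,\hat x_I,y_I)$. If there is no abort, the honest parties output their entries of $y$.

Fix the classical outcomes through Step 4, including $\hat x_I$, and take the remaining quantum state as advice. The rest of $\mathsf H_6$ is efficient, and uses the execution of $\pi$ only through $\rho_I$, $\tau$ and the honest outputs. Semi-honest security therefore gives $\mathsf H_7\approx_c\mathsf H_6$.

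**The simulator.** Hybrid $\mathsf H_7$ uses the honest inputs only in one evaluation of $f$. The simulator runs this hybrid, submits $\hat x_I$ to the ideal functionality, and releases the honest outputs exactly when there is no abort. If an abort occurs before it has submitted inputs, it submits default inputs and aborts. This ideal execution is distributed exactly as $\mathsf H_7$.

The two extractions take $O(k^2\lambda^2)$ calls to the adversary, and the remaining rounds take $O(r)$. All other work takes strict polynomial time. ∎
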